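\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\Wit}{\mathrm{Wit}}

\title{Compact Labelings for First-Order Queries:\\ Merge-Width and Monadic Dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study vertex labels from which a fixed first-order formula with free vertex and set variables can be evaluated without access to the graph. We prove that $O(\log n)$ bits suffice on every class of \emph{bounded merge-width}, and on every class that is locally covered by such graphs with bounded overlap. The case of adjacency was a conjecture of Dreier and Toru\'nczyk. The proof shows that merge sequences can be shortened to logarithmic length. We also prove that a hereditary class has labels of $n^{o(1)}$ bits for all first-order queries if and only if it is \emph{monadically dependent}. The logarithmic schemes extend to counting queries.
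\end{abstract}

\section{Introduction}

In first-order (FO) model-checking, a formula $\varphi$ is fixed and one must decide whether it holds in a given graph. The hereditary classes on which this is fixed-parameter tractable are now known: under the usual complexity assumption, they are the monadically dependent ones \cite{DMT24,DMT26}. The algorithm works along \emph{merge sequences}, decompositions introduced by Dreier and Toru\'nczyk \cite{DT}. The classes of bounded merge-width include those of bounded expansion and those of bounded twin-width, hence those of bounded clique-width and those excluding a minor.

We consider the labeling version of the problem. An encoder sees the graph and gives each vertex a short label. A decoder sees only the labels of vertices $a_1,\dots,a_m$ and of the members of sets $W_1,\dots,W_l$, and must decide whether $\varphi(\bar a,\overline W)$ holds. The sets are unknown to the encoder and may have any size. They can describe, for instance, the failed nodes of a network.

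Courcelle and Vanicat \cite{CV} obtained labels of $O(\log n)$ bits for monadic second-order queries on graphs of bounded clique-width. Courcelle, Gavoille and Kant\'e \cite{CGK} obtained such labels for all FO queries on nicely locally cwd-decomposable classes. On locally cwd-decomposable classes they handled local queries and queries without set arguments, and on classes of bounded expansion they handled bounded queries. They asked about arbitrary queries on locally cwd-decomposable classes, and conjectured an extension to classes that exclude, or locally exclude, a minor.

Later work on labels has mostly concerned adjacency. Logarithmic labels exist for bounded twin-width \cite{tww2}. For bounded merge-width they were conjectured in \cite{DT}, and linear neighborhood complexity \cite{BG} gives $O(\log^2 n)$ bits (see \cite{SZZ}). Drabik et al.\ \cite{Dra} showed that logarithmic adjacency labels follow from \emph{short} merge sequences. They observed that these exist for bounded expansion and bounded twin-width, and conjectured that they exist for bounded merge-width. For monadically dependent classes, almost linear neighborhood complexity \cite{DMMPT} gives adjacency labels of $n^{o(1)}$ bits.

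We prove the conjecture on short merge sequences (Theorem \ref{thm:short}). We then give logarithmic labels for \emph{all FO queries with set arguments} on classes of bounded merge-width and on their local version, with decoding time linear in the input of the decoder (Theorem \ref{thm:main}). This covers the four cases of \cite{CGK} listed above, answers their question, and proves their conjecture for excluded minors. Finally we determine the hereditary classes with subpolynomial labels for all FO queries: they are the monadically dependent ones, and on the others some query needs $n^{\Omega(1)}$ bits. No fixed subpolynomial bound serves all monadically dependent classes, and the conjecture of \cite{CGK} is false for locally excluded minors.

Several of our tools adapt earlier ideas. We represent a merge sequence by a tree with links, as in signed tree models \cite{BGKM}. The sparsity of its contractions is close to the sparse quotients of \cite{Dra} and the tree-ordered minors of \cite{BLNOS}. Shortening by parallel steps comes from \cite{tww2}, and sequences with logarithmically many steps but subpolynomial width are built in \cite{DMPT}. Local types along a decomposition come from \cite{GPPT,DT}. Computations in which each input affects few intermediate values appear in \cite{CV,Tor}. For monadically dependent classes we rely on theorems of \cite{BDG,DMPT,DMT26}; types inside a ball are also counted in \cite{DMT26}.

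Section \ref{sec:def} contains the definitions and Section \ref{sec:local} the facts we need from logic. Section \ref{sec:short} constructs short merge sequences. The labeling schemes and their limits are in Section \ref{sec:main}, and counting queries are treated in Section \ref{sec:count}.

\section{Definitions}\label{sec:def}

A \emph{$C$-graph} $G$ is a finite structure over a fixed finite set $C$ of unary and binary relation symbols. Its domain is $V$, and $n=|V|\ge2$. We regard loops as vertex colors. For distinct $u,v$, the vector $e(u,v)\in\Lambda$ records the binary relations that hold on $(u,v)$, where $\Lambda$ is a fixed power of $\mathbb F_2$. The word \emph{graph} alone means a simple undirected graph, for which $\Lambda=\mathbb F_2$.

FO formulas may have free set variables, which occur in atoms $x\in Y$. A \emph{sentence} has no free vertex variable, and \emph{rank} means quantifier rank. Constants may depend on the class and on the formula. The distance between two sets or tuples is the least distance between their members.

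\begin{defn}[Labeling Scheme]
An \emph{$f$-labeling scheme} for $\varphi(\bar x,\overline Y)$ on a class consists of two algorithms. The encoder gives the vertices of each $n$-vertex member $G$ distinct labels of $O(f(n))$ bits. The decoder receives the labels of $\bar a$ and of the members of each set in $\overline W$, and decides whether $G\models\varphi(\bar a,\overline W)$. We write $\mu$ for the number of labels it receives, and assume $\mu\ge1$.
\end{defn}

A vertex argument can be passed as a singleton set. It is therefore enough to construct schemes for sentences $\varphi(\overline Y)$.

\begin{defn}[Merge-Width \cite{DT}]
A \emph{merge sequence} of $G$ is a sequence $(\cP_t,R_t)_{1\le t\le m}$ with the following properties.
\begin{enumerate}
\item The $\cP_t$ are ever coarser partitions of $V$, from the singletons to $\{V\}$.
\item $R_1\subseteq\dots\subseteq R_m\subseteq\binom V2$.
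\item For $A,B\in\cP_t$, possibly equal, $e(u,v)$ is constant on the pairs $(u,v)\in A\times B$ with $u\ne v$ and $uv\notin R_t$.
\end{enumerate}
Its \emph{radius-$r$ width} is the largest number of parts of $\cP_t$ met by a ball of radius $r$ in $(V,R_{t+1})$, over $t<m$. A class has \emph{bounded merge-width} if, for every $r$, its members have merge sequences of bounded radius-$r$ width. Vertex colors play no role in this definition.
\end{defn}

\begin{defn}[Locally Decomposable Classes]
A class is \emph{locally mw-decomposable} if for every $r$ there are a number $\ell$ and a class $\mathcal D$ of bounded merge-width such that every member $G$ has a family $\cT$ of nonempty vertex sets with these properties:
\begin{enumerate}
\item every ball of radius $r$ of $G$ is contained in a member of $\cT$;
\item every vertex lies in at most $\ell$ members of $\cT$;
\item $G[U]\in\mathcal D$ for all $U\in\cT$.
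\end{enumerate}
\end{defn}

This includes the classes of bounded merge-width (take $\cT=\{V\}$). It also includes the locally cwd-decomposable classes of \cite{CGK}, where $\mathcal D$ has bounded clique-width and each member of $\cT$ meets boundedly many others.

A class of graphs is \emph{monadically dependent} if no FO formula $\varphi(x,y)$ defines all graphs, up to taking induced subgraphs, in vertex-colored members of the class. It is \emph{hereditary} if it is closed under induced subgraphs.

In a graph with linearly ordered nodes, $Y$ is \emph{weakly $\ell$-reachable} from $X$ if $Y$ is the largest node of some path of length at most $\ell$ from $X$ to $Y$. It is \emph{strongly $\ell$-reachable} if, moreover, the inner nodes of the path are smaller than $X$. If every node strongly $\ell$-reaches at most $c$ nodes, itself included, then every node weakly $\ell$-reaches at most $c^\ell$ nodes \cite{KY}.

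\section{Local Formulas and Types}\label{sec:local}

A formula is \emph{$t$-local} if its truth depends only on the substructure induced by the $t$-neighborhood of its vertex arguments. A \emph{basic local sentence} says that there are $m$ vertices, pairwise at distance more than $2t$, which satisfy a $t$-local formula $\psi(x,\overline Y)$. Treating set variables as colors, Gaifman's theorem reads as follows.

\begin{thm}[\cite{Gai}]\label{thm:gaifman}
Every FO formula is equivalent to a Boolean combination of local formulas and basic local sentences. For a sentence, basic local sentences suffice.
\end{thm}

We also need a standard variant. We prove it because its constants must not depend on the number of colors.

\begin{lem}\label{lem:local}
For all $\ell\ge1$ and $p\ge0$ there are $t,h$ such that the following holds in every graph $M$ with any finite number of vertex colors. If two $\ell$-tuples $\bar b,\bar b'$ satisfy the same formulas of rank $h$ in their respective $t$-neighborhoods, then they satisfy the same formulas of rank $p$ in $M$.
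\end{lem}

\begin{proof}
The case $p=0$ is clear. For $p\ge1$, let $t',h'$ be the constants for $(\ell+1,p-1)$. The \emph{local type} of a tuple is the set of formulas of rank $h'$ that it satisfies in its $t'$-neighborhood. Put $\rho=2t'+1$ and $t=4\rho$, and take $h$ large in terms of $\ell,t',h'$. Given $y$, we need $y'$ such that $\bar by$ and $\bar b'y'$ have the same local type.

If $d(y,\bar b)\le3\rho$, the hypothesis provides $y'$. Otherwise take a largest set $X$ of vertices that have the local type of $y$, lie within distance $\rho$ of $\bar b$, and are pairwise at distance more than $2\rho$. Then $|X|\le\ell$, so by the hypothesis the corresponding maximum for $\bar b'$ is also $|X|$. The members of $X\cup\{y\}$ are pairwise at distance more than $2\rho$, so one of them, $y'$, is at distance more than $\rho$ from $\bar b'$. The $t'$-neighborhoods of $\bar by$ and $\bar b'y'$ are then disjoint unions of equivalent pieces.
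\end{proof}

The \emph{type of rank $q$ over $U$} of a vertex is the set of formulas of rank at most $q$, with parameters from $U$, that it satisfies. The following results are used only for Theorem \ref{thm:main} (3).

\begin{thm}\label{thm:known}
Let $G$ range over a monadically dependent class of graphs.
\begin{enumerate}
\item \textup{\cite[Theorem 1.1]{DMPT}} For every $r$, the graph $G$ has a merge sequence of radius-$r$ width $n^{o(1)}$.
\item \textup{\cite[Theorem 1.2]{DMT26}} For every $q$, the vertices of $G$ have at most $(|U|+2)^{O(1)}$ types of rank $q$ over any $U\subseteq V$.
\item \textup{\cite[Theorem 3.5]{BDG}} Let $d$ be a pseudometric on $V$, possibly with infinite values, and let $\cP$ be a partition of $V$. Suppose that, among pairs with $d(u,v)>r$, adjacency depends only on the parts of $u$ and $v$. Then there is a set $U$ of $O(|\cP|^2)$ vertices such that, among pairs with $d(u,v)>5r$, adjacency depends only on the neighborhoods of $u$ and $v$ in $U$.
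\end{enumerate}
\end{thm}

The third statement needs only bounded VC-dimension, which monadically dependent classes have.

\section{Short Merge Sequences}\label{sec:short}

\begin{thm}\label{thm:short}
For all $r,k\ge1$ there is a constant $c$ with the following property. A merge sequence of radius-$(6r+6)$ width at most $k$ can be transformed in polynomial time into one of length at most $c\log n$ and radius-$r$ width at most $c$, in which every part is the union of at most two parts of the preceding partition.
\end{thm}

Fix $r$, $k$ and the given sequence $(\cP_t,R_t)_{t\le m}$. We encode the sequence by a tree with links, and then rebuild it by releasing the nodes of this tree in parallel rounds.

\subsection{The tree and its contractions}

Put $\cP_{m+1}=\{V\}$ and $R_{m+1}=\binom V2$. For each $t$ choose a function $e_t(u,v)$ that depends only on the parts of $u$ and $v$ in $\cP_t$ and agrees with $e$ outside $R_t$. We take $e_1=e$ and $e_{m+1}=0$.

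For $t\le m$ and $A,B\in\cP_t$, let $\lambda_t(A,B)$ be the value of $e_t-e_{t+1}$ on the pairs of distinct vertices in $A\times B$, or $0$ if there are none. If it is nonzero, we call $(A,B)$ a \emph{link of time $t$}; all these pairs then belong to $R_{t+1}$. We also count $(V,V)$ as a link of time $m$. Let $\lambda(A,B)$ be the sum of $\lambda_t(A,B)$ over the times at which it is defined. Then
\begin{equation}\label{eq:sum}
e(u,v)=\sum_{A\ni u,\ B\ni v}\lambda(A,B).
\end{equation}

Let $F$ consist of the singletons and of the sets that occur in links. It is a laminar family of fewer than $2n$ sets. Let $t(A)$ be the last time of a link involving $A$, or $1$ if there is none. Then $A\in\cP_{t(A)}$, so $A\subsetneq B$ implies $t(A)<t(B)$. Any two vertices of $A$ are at distance at most $2$ in $(V,R_{t(A)+1})$.

The graph $\Gamma$ has node set $F\cup V$. Its \emph{tree edges} form the inclusion tree of $F$, with each vertex $v$ attached as a leaf below $\{v\}$. Its \emph{link edges} join distinct linked sets. A node is an ancestor of itself.

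Given $S\subseteq F$, we call the nodes of $S$ \emph{marked}. Vertices are never marked. The \emph{zones} are the components of the tree after deleting $S$, and $\Gamma_S$ is obtained from $\Gamma$ by contracting each zone to a node.

\begin{lem}\label{lem:sparse}
For every $S$, the nodes of $\Gamma_S$ can be ordered so that each weakly $(2r+2)$-reaches at most $\omega:=(2k)^{2r+2}$ nodes.
\end{lem}

\begin{proof}
Zones consisting of a single vertex have degree one. We put them first and ignore them. Every other node of $\Gamma_S$ is a subtree with a top $A\in F$, and we order these nodes by $t(A)$, breaking ties arbitrarily. It suffices to show that each node $X_0$ strongly $(2r+2)$-reaches at most $2k$ nodes.

Let $X_0,\dots,X_j$ be a path witnessing strong reachability, with $j\ge1$ and tops $A_0,\dots,A_j$. Put $t=t(A_0)$ and fix $a\in A_0$. For $i<j$, the set $A_i$ has diameter at most $2$ in $(V,R_{t+1})$, and all links at members of $X_i$ have time at most $t$. Let the last edge of the path join $B\in X_{j-1}$ to $B'\in X_j$. Choose $u\in B'$, with $u\in B\cap B'$ if this is a tree edge. Then $u$ is within distance $3j\le6r+6$ of $a$ in $(V,R_{t+1})$. So the part $P\in\cP_t$ containing $u$ is one of at most $k$ parts determined by $X_0$.

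Since $t(A_j)\ge t$, we have $P\subseteq A_j$. Moreover, either $B'\subseteq P$, or $B'$ is the parent of $B$ and $B\subseteq P$. The subtree $X_j$ contains the tree path from $B'$ to $A_j$. Hence it contains $P$ or the smallest member of $F$ strictly containing $P$. The node $X_0$ also has this form, with $P=A_0$. This leaves at most $2k$ possibilities.
\end{proof}

An \emph{$S$-path} is a path of $\Gamma$ with no marked inner node. Its \emph{cost} is its number of link edges, and $d_S(x,y)$ is the least cost of an $S$-path from $x$ to $y$. The triangle inequality holds whenever the middle node is unmarked, so $d_S$ is a pseudometric on $V$. An $S$-path of cost $j$ gives a walk of length at most $j+2$ in $\Gamma_S$. We put
\[
N^j_S(x)=\{s\in S: d_S(x,s)\le j\},
\]
and we let $\theta^j_S(x)$ be the restriction of $d_S(x,\cdot)$ to $N^j_S(x)$.

For $v\in V$, let $\hat v$ be its lowest marked ancestor, or $\bot$ if there is none. The ancestors of $v$ in $F$ that lie in its zone are \emph{local}; the others are the ancestors of $\hat v$. For $s,s'\in S$ define
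\[
g_v(s)=\sum_{A\text{ local},\ B\supseteq s}\lambda(A,B),\qquad
g'_v(s)=\sum_{A\text{ local},\ B\supseteq s}\lambda(B,A),\qquad
\gamma(s,s')=\sum_{A\supseteq s,\ B\supseteq s'}\lambda(A,B).
\]
These functions are $0$ when an argument is $\bot$. The \emph{profile} of $v$ is $(\theta^r_S(v),\hat v,g_v,g'_v)$.

\begin{lem}\label{lem:profile}
\leavevmode
\begin{enumerate}
\item[(a)] Let $s'$ be the lowest ancestor of $s$ in $N^1_S(v)$, or $\bot$ if there is none. Then $g_v(s)=g_v(s')$ and $g'_v(s)=g'_v(s')$.
\item[(b)] If $d_S(u,v)>1$, then $e(u,v)=g_u(\hat v)+g'_v(\hat u)+\gamma(\hat u,\hat v)$.
\item[(c)] For $S'\subseteq S$ and any $j$, the function $\theta^j_S(v)$ determines $\theta^j_{S'}(v)$. Likewise $(\hat v,g_v,g'_v)$ for $S$ determines the same triple for $S'$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose $B\supseteq s$ is equal or linked to a local ancestor of $v$. The highest marked node on the tree path from $s$ to $B$ lies in $N^1_S(v)$. Hence $B\supseteq s'$, and the sums have the same nonzero terms.

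(b) In (\ref{eq:sum}), the terms with $A$ local for $u$ and $B$ local for $v$ vanish. The other terms form the three sums.

(c) For distances, cut an $S'$-path from $v$ at its first node in $S$. For the triple, note that $\hat v$ determines the new lowest marked ancestor and the ancestors that become local.
\end{proof}

\subsection{Releasing nodes in parallel}

Put $f_0=2$, and for $1\le j\le r$ put
\[
D_j=40r\omega f_{j-1},\qquad f_j=D_jf_{j-1}.
\]
For fixed $r$, these numbers are polynomial in $k$. A node $s\in S$ is \emph{light} if $|N^j_S(s)|\le D_j$ for all $1\le j\le r$, and at most one marked node has $s$ as its lowest marked proper ancestor.

A \emph{release sequence} is a sequence $F=S_0\supseteq S_1\supseteq\cdots$ in which the nodes of $I_i:=S_i\setminus S_{i+1}$ are light for $S_i$ and pairwise at $d_{S_i}$-distance more than $r$. These nodes are \emph{released at step $i$}. We call $i$ a \emph{level}, and write $d_i,N^j_i,\theta^j_i$ for the objects associated with $S_i$. An $S_{i+1}$-path of cost at most $r$ contains at most one node of $I_i$. Therefore
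\begin{equation}\label{eq:dist}
d_{i+1}(x,y)=\min\Big\{d_i(x,y),\ \min_{s\in I_i}\big(d_i(x,s)+d_i(s,y)\big)\Big\}
\end{equation}
whenever either side is at most $r$. In particular, distances up to $r$ from a node of $I_i$ do not change at step $i$.

\begin{lem}\label{lem:last}
Let $x$ be unmarked at level $i$, and let $j\le r$.
\begin{enumerate}
\item[(a)] Suppose the zone of $x$ is not a single vertex. Let $s$ be its last released node, released at step $i'$. If $d_i(x,y)\le j$, then either $d_{i'}(s,y)\le j$, or $d_i(s',y)\le j-1$ for some $s'\in N^j_{i'}(s)$ that is unmarked at level $i$.
\item[(b)] $|N^j_i(x)|\le f_j$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Take an $S_i$-path of cost at most $j$ from $s$ to $y$. If it has no inner node in $S_{i'+1}$, the first alternative follows from (\ref{eq:dist}). Otherwise let $s'$ be the first such node. Then $s'\in N^j_{i'}(s)$ by (\ref{eq:dist}). Since $s'$ was released after $s$, it lies in another zone, so the path uses a link edge before reaching $s'$.

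(b) Call a marked node a \emph{hole} of the zone containing its parent. We check by induction that each zone has at most one hole. Releasing $s$ unites $s$ with the zones adjacent to it in the tree, and no two nodes released at the same step enter the same zone. The zone above $s$, if any, had $s$ as its only hole. The holes of the new zone are thus the marked nodes whose lowest marked proper ancestor was $s$, and there is at most one. Adding the parent of the top of the zone gives $|N^0_i(x)|\le2$.

For $j\ge1$, a zone that is a single vertex reaches only its parent. For the other zones, (a) and induction on $j$ show that each of the at most $D_j$ nodes of $N^j_{i'}(s)$ accounts for at most $f_{j-1}$ nodes of $N^j_i(x)$.
\end{proof}

\begin{lem}\label{lem:pairs}
For $1\le j\le2r$, every $S'\subseteq S_i$ contains at most $2\omega f_{\lfloor j/2\rfloor}|S'|$ unordered pairs at $d_i$-distance at most $j$.
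\end{lem}

\begin{proof}
Take an $S_i$-path of cost at most $j$ joining such a pair, and let $Z$ be the largest node of the corresponding walk in $\Gamma_{S_i}$. It is weakly $(2r+2)$-reachable from both ends. There are at most $\omega|S'|$ pairs for which $Z$ is an end. Otherwise $Z$ is a zone, and one end is within distance $\lfloor j/2\rfloor$ of it. There are $|S'|$ choices for the other end, at most $\omega$ for $Z$, and at most $f_{\lfloor j/2\rfloor}$ for the first end.
\end{proof}

\begin{lem}\label{lem:release}
Let $S_0,\dots,S_i$ be a release sequence, and declare at most $|S_i|/8$ nodes forbidden. The sequence can be extended by releasing at least $|S_i|/(4D_r)$ nodes, none of them forbidden.
\end{lem}

\begin{proof}
For $1\le j\le r$, Lemma \ref{lem:pairs} shows that the average of $|N^j_i(s)|$ over $s\in S_i$ is at most $1+4\omega f_{j-1}\le5\omega f_{j-1}$. So at most $|S_i|/(8r)$ nodes have $|N^j_i(s)|>D_j$. At most $|S_i|/2$ nodes are the lowest marked proper ancestor of two or more marked nodes. Hence at least $|S_i|/4$ nodes are light and not forbidden. Choose among them greedily; each choice excludes at most $D_r$ candidates.
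\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:short}]
We first count profiles at a level with $S_i\ne\emptyset$. Join two marked nodes when they are at distance at most $2r$. By Lemma \ref{lem:pairs} this graph is $4\omega f_r$-degenerate, so it has $O(|S_i|)$ cliques. Each set $N^r_i(v)$ is a clique of size at most $f_r$, and by Lemma \ref{lem:profile} (a) it supports boundedly many profiles. So there are at most $c_1|S_i|$ profiles, for a constant $c_1$. If $S_i=\emptyset$, there is one.

We build a release sequence together with partitions $\cQ_i$ of $V$, such that the vertices of each part have the same profile. We start with the singletons and stop at the level $L$ where $S_L=\emptyset$ and $\cQ_L=\{V\}$. Put $D=16c_1f_r$. There are two kinds of steps.

\emph{Release step.} This applies when $S_i\ne\emptyset$ and $|\cQ_i|\le2c_1|S_i|$. Each part is within distance $r$ of at most $f_r$ marked nodes. So at most $|S_i|/8$ marked nodes are within distance $r$ of more than $D$ parts. Forbid them, apply Lemma \ref{lem:release}, and put $\cQ_{i+1}=\cQ_i$. Profiles remain constant on parts by Lemma \ref{lem:profile} (c).

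\emph{Merge step.} In all other cases there are at least twice as many parts as profiles. Put $S_{i+1}=S_i$, and merge parts with equal profiles in pairs, leaving at most one unpaired part per profile. Then $|\cQ_{i+1}|\le\frac34|\cQ_i|$.

Each step reduces $|S_i|$ or $|\cQ_i|$ by a constant factor, and neither ever grows. Hence $L=O(\log n)$.

For $\rho\le r$, a \emph{$\rho$-block} at level $i$ is a singleton, or a part $Q\in\cQ_{i'}$ with $i'<i$ and $d_{i'}(Q,I_{i'})\le\rho$.

\begin{claim}\label{claim:blocks}
There is a constant $\kappa$ such that, for $\rho\le r$ and $x$ unmarked at level $i$, the vertices within $d_i$-distance $\rho$ of $x$ are covered by at most $\kappa$ $\rho$-blocks.
\end{claim}

Indeed, put $\kappa_0=D$ and $\kappa_j=D+D_j\kappa_{j-1}$. By induction on $j\le\rho$, the vertices within distance $j$ of $x$ are covered by $\kappa_j$ $\rho$-blocks. This is clear if the zone of $x$ is a single vertex. Otherwise apply Lemma \ref{lem:last} (a). Its first alternative is covered by the at most $D$ parts of $\cQ_{i'}$ within distance $j$ of $s$, and its second by induction. Take $\kappa=\kappa_r$.

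Now let $R'_i$ be the set of pairs $uv$ with $d_i(u,v)\le1$. By Lemma \ref{lem:profile} (b), $(\cQ_i,R'_i)_{0\le i\le L}$ is a merge sequence. Every block at level $i+1$ lies in a part of $\cQ_{i+1}$. So a ball of radius $r$ in $(V,R'_{i+1})$ meets at most $\kappa$ parts of $\cQ_{i+1}$, hence at most $2\kappa$ parts of $\cQ_i$. All steps take polynomial time.
\end{proof}

\section{Labeling Schemes for First-Order Queries}\label{sec:main}

\begin{thm}[First Main Theorem]\label{thm:main}
Let $\varphi(\bar x,\overline Y)$ be any FO formula.
\begin{enumerate}
\item On every class of $C$-graphs of bounded merge-width, $\varphi$ has a $\log$-labeling scheme with decoding time $O(\mu\log n)$. The encoder runs in polynomial time when given a merge sequence of bounded width for a radius depending on $\varphi$.
\item The same holds on every locally mw-decomposable class, the encoder being given suitable covers and merge sequences for their members.
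\item On every monadically dependent class of graphs, $\varphi$ has an $n^{o(1)}$-labeling scheme with decoding time $\mu^{O(1)}n^{o(1)}$.
\end{enumerate}
\end{thm}

If the decompositions are not given, the encoder can find them by exhaustive search. Throughout the proof, $\varphi(\overline Y)$ is a sentence of rank $q\ge1$.

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
Put $\rho_p=4^p$ and $r=3\rho_q$, and take the sequence $(S_i,\cQ_i)_{0\le i\le L}$ from the proof of Theorem \ref{thm:short}. We attach to each part a \emph{value} that depends on the arguments $\overline W$. Values range over sets of bounded size, each is computed from boundedly many values of the level below, and a vertex affects boundedly many values per level.

\medskip\noindent\emph{Cells.}
For $0\le p<q$ we define at each level a partition of $V$ into \emph{$p$-cells}. At level $0$ they are the singletons. At step $i$, a vertex $v$ is \emph{captured} if $d_i(v,I_i)\le\rho_p$. The captured vertices are regrouped into \emph{new} cells according to $\theta^{\rho_p}_i(v)$, and the other cells are kept.

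By Lemma \ref{lem:profile} (c) and induction, $\theta_i^{\rho_p}$ is constant on each $p$-cell of level $i$. So a cell is captured entirely or not at all, and cells only merge. A $p$-cell has diameter at most $2\rho_p$. Every $\rho_p$-block lies in a $p$-cell, so by Claim \ref{claim:blocks} a ball of radius $\rho_p$ meets at most $\kappa$ $p$-cells. We choose a \emph{center} in each cell, and keep it as long as the cell is kept.

\medskip\noindent\emph{Types.}
Fix $\overline W$ and a level $i$. For a tuple $\bar a$ of vertices with $1\le|\bar a|\le q-p$, the type $\tp^i_p(\bar a)$ consists of the following data.
\begin{enumerate}
\item[(a)] For each entry $a$: its colors, the sets of $\overline W$ containing it, $\hat a$, $g_a$, $g'_a$ and $\theta_i^{\rho_p}(a)$.
\item[(b)] For each two entries: whether they are equal, the value of $e$ if they are not, and their $d_i$-distance if it is at most $\rho_p$.
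\item[(c)] If $p\ge1$: the multiset of the sets $\{\tp^i_{p-1}(\bar ay):y\in Z\}$, where $Z$ ranges over the $(p-1)$-cells with $d_i(Z,\bar a)\le\rho_{p-1}$. We call these cells \emph{near} $\bar a$.
\end{enumerate}
There are at most $q\kappa$ near cells, and they lie entirely within distance $3\rho_{p-1}$ of $\bar a$. By induction, $\tp^i_p(\bar a)$ involves only vertices and marked nodes within distance $\rho_p$ of $\bar a$. Once $N_i^{\rho_p}(a)$ is fixed for each entry $a$, the type has boundedly many possibilities, whatever $\overline W$ is.

Below, \emph{computed} means computed by a procedure that knows $G$ and its decomposition, but has no access to the tuples or to $\overline W$ beyond the stated data.

\begin{claim}\label{claim:compose}
The rank-$p$ types of the nonempty subtuples of $\bar a$, in any order, can be computed from $\tp^i_p(\bar a)$. If $d_i(\bar a,\bar b)>\rho_p$, then $\tp^i_p(\bar a\bar b)$ can be computed from $\tp^i_p(\bar a)$ and $\tp^i_p(\bar b)$.
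\end{claim}

\begin{proof}[Proof of Claim \ref{claim:compose}]
Use induction on $p$. A cell near a subtuple is near $\bar a$, and item (b) of the types $\tp^i_{p-1}(\bar ay)$ tells which cells these are. This gives the first statement, and also shows that a type determines the types of lower rank.

For the second, Lemma \ref{lem:profile} (b) gives $e$ between $\bar a$ and $\bar b$. If $y$ lies in a cell near $\bar a$, then $d_i(\bar ay,\bar b)>\rho_p-3\rho_{p-1}=\rho_{p-1}$. So no cell is near both tuples, and $\tp^i_{p-1}(\bar a\bar by)$ is obtained by induction. Cells near $\bar b$ are treated symmetrically.
\end{proof}

\noindent\emph{Values.}
The \emph{content} of a $p$-cell $Z$ at level $i$ is $\{\tp^i_p(y):y\in Z\}$. The \emph{value} of $Q\in\cQ_i$ records, for each $p<q$ and each content, the number of $p$-cells that have this content and have their center in $Q$, truncated at $q\kappa+1$.

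All vertices of these cells have the same $\theta_i^{\rho_p}$ as the vertices of $Q$. So the value of $Q$ ranges over a set of bounded size. It depends only on the members of $\overline W$ within distance $3\rho_{q-1}\le\rho_q$ of $Q$.

At level $L$ all distances are $0$ and every cell is near every tuple. Hence $\tp^L_p(\bar a)$ determines the formulas of rank $p$ satisfied by $\bar a$ in $(G,\overline W)$, and the value of $V$ determines the truth of $\varphi$.

\begin{claim}\label{claim:update}
At a release step $i$, the type $\tp^{i+1}_p(\bar a)$ can be computed from $\tp^i_p(\bar a)$ and the level-$i$ values of the parts $Q$ such that $d_i(Q,s)+d_i(s,\bar a)\le\rho_p$ for some $s\in I_i$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:update}]
Items (a) and (b) are updated by Lemma \ref{lem:profile} (c) and (\ref{eq:dist}). For (c) we use induction on $p$. Put $\rho=\rho_{p-1}$; all cells below are $(p-1)$-cells.

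If $d_{i+1}(y,\bar a)\le3\rho$, then by (\ref{eq:dist}) every value needed to update $\tp^i_{p-1}(\bar ay)$ is available. So it suffices to find the sets
\[
\Sigma(Z)=\{\tp^i_{p-1}(\bar ay):y\in Z\}
\]
for a family of cells $Z$ of level $i+1$ that lie within distance $3\rho$ of $\bar a$ and include all near cells. We then update these sets by induction, and discard the cells that item (b) shows not to be near.

A cell that is not captured is near $\bar a$ at level $i+1$ if and only if it is near at level $i$, by (\ref{eq:dist}). Its set $\Sigma(Z)$ is listed in $\tp^i_p(\bar a)$, where item (a) shows that it is not captured.

A new cell $Z$ consists of all $y$ with $\theta^\rho_i(y)=\theta$, for a function $\theta$ with $\theta(s)\le\rho$ for some $s\in I_i$. It can be near only if $d_i(s,\bar a)\le2\rho$, and then it lies within distance $3\rho$ of $\bar a$. Consider each such $Z$. It is a union of cells of level $i$, which we call \emph{old}. The contributions to $\Sigma(Z)$ of the old cells near $\bar a$ are listed in $\tp^i_p(\bar a)$ and are recognized by $\theta$.

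For $y$ in any other old cell, $\tp^i_{p-1}(\bar ay)$ is computed from $\sigma=\tp^i_{p-1}(y)$ by Claim \ref{claim:compose}. It remains to decide which types $\sigma$ occur in these cells. This happens exactly when the number of old cells containing a vertex of type $\sigma$ exceeds the number of those near $\bar a$. The second number is at most $q\kappa$ and is computed from $\tp^i_p(\bar a)$. The cells counted by the first have their centers in parts within distance $\rho$ of $s$. The values of these parts are available, and they give the first number truncated at $q\kappa+1$.
\end{proof}

We now specify the \emph{inputs} of a part $Q\in\cQ_{i+1}$, which are parts of $\cQ_i$ whose values determine its value.

At a merge step, cells and types do not change. The inputs are the one or two parts forming $Q$, and we add their counts, with truncation.

At a release step with $d_i(Q,I_i)>\rho_q$, the only input is $Q$. The cells centered in $Q$ are kept, and Claim \ref{claim:update} updates their contents without further values.

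Otherwise there is a unique $s\in I_i$ with $d_i(Q,s)\le\rho_q$, since $r\ge2\rho_q$. The inputs are the at most $D$ parts within distance $\rho_q$ of $s$. For each $p$ with $d_i(Q,s)>\rho_p$, we argue as in the previous case. For the other $p$, every $p$-cell of level $i+1$ centered in $Q$ is new. It is a union of old cells centered in input parts and recognized by $\theta_i^{\rho_p}$. So the inputs give the level-$i$ types of its vertices, and Claim \ref{claim:update} updates them.

In all cases the value of $Q$ is given by a table of bounded size. The encoder builds this table by running the procedures above.

\medskip\noindent\emph{Labels.}
The pairs $(i,Q)$ with $Q\in\cQ_i$ form a tree $T$ of depth $L$, in which each node has at most two children. Order the children, and number the possible values of each node, once and for all. The \emph{default} value of a node is its value when all sets of $\overline W$ are empty. A node $(i,Q)$ is \emph{active} for a vertex $v$ if $d_i(v,Q)\le\rho_q$.

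Let $T_v$ consist of the nodes $(i,Q)$ with $d_i(v,Q)\le r$ and of their children. It is closed under taking parents, and has at most $3\kappa$ nodes per level by Claim \ref{claim:blocks}. It contains the inputs of every active node $(i+1,Q)$. Indeed, an input $Q'$ that is not a child occurs at a release step and satisfies $d_{i+1}(v,Q')\le3\rho_q=r$, so $(i,Q')$ is the child of a node $(i+1,Q')$ of the first kind.

The label of $v$ lists $T_v$ level by level from the root. For each node it gives the position of its parent in the preceding list, its index as a child, its default value, and whether it is active. For an active node it adds the table and the positions of the inputs. The only active node of level $0$ is $(0,\{v\})$. It identifies $v$, and its table gives its value in terms of the sets containing $v$. The label also lists the values of the root for which $\varphi$ holds. Each level takes $O(1)$ bits, so the label has $O(\log n)$ bits.

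The decoder overlays the given trees $T_v$ from the root down, and evaluates their union from the bottom up. A node that is active for no given vertex has its default value. Any other node is evaluated by its table. This takes time $O(\mu\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
By Theorem \ref{thm:gaifman} we may assume that $\varphi$ is a basic local sentence, with parameters $m,t\ge1$ and $\psi$. Take a cover $\cT$ for radius $4tm$ and order it. Give each vertex a \emph{home} in $\cT$ that contains its ball of radius $4tm$.

Given $\overline W$, let $J$ be the graph on the vertices satisfying $\psi$ in which two vertices are adjacent when their distance in $G$ is at most $2t$. We must decide whether $J$ has an independent set of size $m$.

For $U\in\cT$ define $c_U(\overline W)$ as follows. If some vertex of $J$ with home $U$ is at distance exactly $2m-2$ in $J$ from some vertex, put $c_U=m$. Otherwise let $c_U$ be the independence number, truncated at $m$, of the union of the components of $J$ whose least home is $U$.

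In the first case, a shortest path of $J$ contains $m$ independent vertices. If this case never occurs, every component is counted exactly once. Hence $\varphi(\overline W)$ holds if and only if $\sum_Uc_U(\overline W)\ge m$.

The definition of $c_U$ explores $G$ only within distance $2t(2m-2)+t\le4tm$ of the vertices with home $U$. So each statement $c_U\ge j$ is a fixed FO sentence about $G[U]$ with two more colors, one for the vertices with home $U$ and one for those with an earlier home. Part (1) applies to these sentences.

The label of $v$ contains its name and the number $\sum_Uc_U(\overline\emptyset)$. For each of the at most $\ell$ sets $U\ni v$, it also contains the name of $U$, the number $c_U(\overline\emptyset)$, and the labels of $v$ for the sentences $c_U\ge j$ with $1\le j\le m$. As $|\cT|\le\ell n$, this takes $O(\log n)$ bits. The decoder computes $c_U(\overline W)$ for the sets $U$ that contain a given vertex, and corrects the stored sum. The other terms are unchanged.
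\end{proof}

The tables of part (1) are too large when the width grows with $n$. For part (3) we show instead that each vertex can carry a short list of witnesses for the quantifiers.

\begin{proof}[Proof of Theorem \ref{thm:main} (3)]
Write $\varphi$ in prenex form with $q$ quantifiers. Let $t\ge1$ and $h$ be given by Lemma \ref{lem:local} for single vertices and rank $q$. Put $\rho=15t$ and $r=10\rho$. By Theorem \ref{thm:known} (1) we can apply Section \ref{sec:short} with $k=n^{o(1)}$. Iterating Lemma \ref{lem:release} with no forbidden nodes gives a release sequence ending with $S_L=\emptyset$. The numbers $\omega$, $f_r$ and $L=O(D_r\log n)$ are all $n^{o(1)}$.

At level $i$, assign to each vertex $v$ the largest zone, in the order of Lemma \ref{lem:sparse}, within distance $3\rho$ of $v$. Vertices with the same assigned zone form a \emph{group}; this is the neighborhood cover construction of \cite{GKS}. If $d_i(a,v)\le3\rho$, the zone assigned to $v$ is weakly $6\rho$-reachable from the zone of $a$. So a ball of radius $3\rho$ meets at most $\omega$ groups. At level $0$ the groups are singletons, and at level $L$ there is one group.

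\begin{claim}\label{claim:classes}
Each group of level $i+1$ can be partitioned into $n^{o(1)}$ \emph{classes} with the following property. For every $A\subseteq V$, two vertices of one class that are both at $d_i$-distance more than $\rho$ from $A$ have the same type of rank $q$ over $A$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:classes}]
Let $z$ be a node of the zone assigned to the group. Put
\[
B=\{v\in V:d_{i+1}(z,v)\le4\rho\},\qquad O=V\setminus B,\qquad S^*=\{s\in S_i:d_{i+1}(z,s)\le4\rho+1\}.
\]
The set $S^*$ contains at most $f_r$ nodes of $S_{i+1}$ and at most one node of $I_i$. From now on we work at level $i$. For $u\in B$ we have $N^1_i(u)\subseteq S^*$, and in particular $\hat u\in S^*\cup\{\bot\}$.

Partition $V$ according to membership in $B$ and to the lowest ancestor in $S^*$. This gives at most $2(f_r+2)$ sets. Let $X\subseteq B$ and $Y$ be two of them, possibly equal. By Lemma \ref{lem:profile} (a) and (b), there are functions $\alpha,\beta$ such that
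\[
e(u,v)=\alpha(u)+\beta(v)\qquad\text{for all }u\in X,\ v\in Y\text{ with }d_i(u,v)>1.
\]

We choose representatives as in \cite{BDG}. If a set has three vertices pairwise at distance more than $2$, they are its representatives. Otherwise we split it into at most two sets, each within distance $2$ of a single representative that belongs to it. Let $U_0$ be the set of all representatives, and let $X,Y$ now denote sets after splitting.

Suppose $u\in X$, $v\in Y$ and $d_i(u,v)>3$. If $Y$ has one representative $y$, then $d_i(u,y)>1$ and $\alpha(u)=e(u,y)+\beta(y)$. If it has three, this equality holds for at least two of them, and we take the majority. So $\alpha(u)$ is determined by $X$, $Y$ and the neighborhood of $u$ in $U_0$. The same argument applies to $\beta(v)$. Refine the partition by neighborhoods in $U_0$. By Theorem \ref{thm:known} (2), the resulting partition $\cP$ has $n^{o(1)}$ parts.

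Define a pseudometric by
\[
d^*(u,v)=\min\{d_i(u,v),\ d_i(u,O)+d_i(v,O)\}.
\]
A pair with $d^*(u,v)>3$ has an end in $B$, so its adjacency depends only on its parts in $\cP$. Theorem \ref{thm:known} (3) gives a set $U$ of size $n^{o(1)}$ such that, when $d^*(u,v)>15$, adjacency depends only on neighborhoods in $U$.

Color each vertex by its neighborhood in $U$. Complement the adjacency between two colors, possibly equal, whenever their pairs with $d^*>15$ are edges. In the resulting colored graph $M$, every edge has $d^*$-length at most $15$. Without quantifiers, $M$ is definable in $G$ with parameters from $U$, and $G$ is definable in $M$.

The classes are the types of rank $h+t$ over $U$ of the vertices of the group. There are $n^{o(1)}$ of them by Theorem \ref{thm:known} (2). Let $b,b'$ lie in one class, at $d_i$-distance more than $\rho$ from $A$. They satisfy the same formulas of rank $h$ in their $t$-neighborhoods in $M$. They are also at $d_i$-distance more than $\rho$ from $O$, hence at $d^*$-distance more than $15t$ from $A$. So these neighborhoods avoid $A$. Give each vertex of $A$ a new color of its own, and apply Lemma \ref{lem:local}.
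\end{proof}

\begin{claim}\label{claim:witness}
There are sets $\Wit(a)\ni a$ of size $n^{o(1)}$, for $a\in V$, such that for every nonempty $A\subseteq V$, every type of rank $q$ over $A$ that is realized in $G$ is realized in $\Wit(A):=\bigcup_{a\in A}\Wit(a)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:witness}]
For each $i<L$ and each class $\sigma$ of level $i+1$, fix a maximal sequence $y_1,y_2,\dots$ of vertices of $\sigma$ pairwise at $d_i$-distance more than $2\rho$. Whenever $d_{i+1}(a,\sigma)\le3\rho$, put $y_1$ in $\Wit(a)$. At most one $y_j$ satisfies $d_i(a,y_j)\le\rho$; if there is one, put its successor in $\Wit(a)$, if it has one. Add $a$ itself. At each level at most $\omega n^{o(1)}$ classes contribute, so $|\Wit(a)|=n^{o(1)}$.

Let $b\notin A$. Since $d_0(b,A)=\infty$ and $d_L(b,A)=0$, there is $i$ with
\[
d_i(b,A)>3\rho\ge d_{i+1}(b,A).
\]
Let $\sigma$ be the class of $b$ at level $i+1$. By maximality some $y_j$ is within $d_i$-distance $2\rho$ of $b$, so it satisfies $d_i(y_j,A)>\rho$. Take the least $j$ with $d_i(y_j,A)>\rho$. By Claim \ref{claim:classes}, $y_j$ has the type of $b$ over $A$. If $j=1$, then $y_j\in\Wit(a)$ for any $a\in A$ with $d_{i+1}(a,b)\le3\rho$. If $j>1$, then $y_j\in\Wit(a)$ for any $a\in A$ with $d_i(a,y_{j-1})\le\rho$.
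\end{proof}

The classes also give adjacency labels of $n^{o(1)}$ bits. At each level, a vertex $u$ stores the names of its own group and class, and of the groups within distance $\rho$ of it. For each class of such a group at level $i+1$, it stores whether it is adjacent to the members at $d_i$-distance more than $\rho$. This bit is well defined by Claim \ref{claim:classes} with $A=\{u\}$. For $v\ne u$, there is $i$ such that $u$ lists the group of $v$ at level $i+1$ but not at level $i$. Then $d_i(u,v)>\rho$, and the stored bit gives the adjacency.

The label of $v$ lists the sets $\Wit^j(\{v\})$ for $0\le j\le q$, each vertex being represented by its adjacency label. It has $n^{o(1)}$ bits. Let $A_0$ be the union of the sets in $\overline W$, and let $A_j=\Wit(A_{j-1})$. The decoder recovers $A_0\subseteq\dots\subseteq A_q$ and $G[A_q]$. It evaluates $\varphi$ by brute force, with the $j$-th quantifier ranging over $A_j$.

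To see that this is correct, fix values in $A_{j-1}$ for the first $j-1$ variables, and write each atom $x\in Y$ as a disjunction of equalities with members of $A_0$. The scope of the $j$-th quantifier is then a formula of rank at most $q$ with parameters in $A_{j-1}$. By Claim \ref{claim:witness}, restricting this quantifier to $A_j$ does not change the truth value. Apply this for $j=1,\dots,q$ in turn.
\end{proof}

Labels identify vertices, so the length in parts (1) and (2) is optimal up to a constant factor. In part (3), neither the hypothesis nor the bound can be improved.

\begin{prop}\label{prop:limits}
\leavevmode
\begin{enumerate}
\item If a hereditary class of graphs is not monadically dependent, then some FO formula $\varphi(x,y)$ requires labels of $n^{\varepsilon}$ bits on it, for some $\varepsilon>0$ and infinitely many $n$.
\item For every function $f(n)=n^{o(1)}$ there is a hereditary class of bounded local tree-width on which adjacency has no $f$-labeling scheme.
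\end{enumerate}
\end{prop}

\begin{proof}
Both statements use the same count. If labels of at most $b$ bits distinguish $2^M$ graphs on a fixed set of $N$ vertices, then $(b+1)N\ge M$.

(1) By \cite[Theorem 1.8]{DMT24}, the class efficiently interprets all graphs. In particular, there are $\varphi(x,y)$ and $c$ such that every graph on $N\ge2$ vertices is defined by $\varphi$ on a subset of a member of the class with at most $N^c$ vertices. Apply the count with $M=\binom N2$.

(2) For each $g\ge3$ and all large $n$, the usual deletion argument gives a graph with $n$ vertices, girth more than $g$, and at least $n^{1+1/g}$ edges. Choose one, $H_g$, with $n^{1/g}-1>g\,f(n)$. Take the class of all subgraphs of the graphs $H_g$. For each radius, the balls induce forests in all but finitely many members, so the local tree-width is bounded. The spanning subgraphs of $H_g$ require labels of $n^{1/g}-1$ bits.
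\end{proof}

Classes of bounded local tree-width are monadically dependent and locally exclude a minor. So statement (2) also refutes the conjecture of \cite{CGK} for locally excluded minors.

\section{Extension to Counting Queries}\label{sec:count}

The \emph{counting query} of $\varphi(x_1,\dots,x_m,\overline Y)$, where $m\ge1$, asks for the number of tuples $\bar a$ with $G\models\varphi(\bar a,\overline W)$, given the labels of $\overline W$. The next theorem was proved in \cite{CGK} for nicely locally cwd-decomposable classes.

\begin{thm}[Second Main Theorem]\label{thm:count}
On every locally mw-decomposable class, the counting query of an FO formula has a $\log^2$-labeling scheme. Counting modulo a fixed integer has a $\log$-labeling scheme.
\end{thm}

\begin{proof}
Suppose first that the merge-width is bounded. Let $p$ be the rank of $\varphi$, and use the proof of Theorem \ref{thm:main} (1) with $q=p+m$, so that $m\rho_p\le\rho_q$.

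At level $i$, join two positions of a tuple when their entries are at distance at most $\rho_p$. The resulting \emph{components} can be read from $\tp^i_p$. For $Q\in\cQ_i$ and each type $\tau$ of a connected tuple of length at most $m$, store with the value of $Q$ the number of tuples of type $\tau$ whose first entry is in $Q$. Boundedly many types can occur, and these numbers depend only on the members of $\overline W$ within distance $\rho_q$ of $Q$. At level $L$ all tuples are connected, so the numbers at the root give the answer.

The same inputs as before determine the new numbers. At a merge step we add them. At a release step with $d_i(Q,I_i)>\rho_q$, the connected tuples starting in $Q$ do not change, and Claim \ref{claim:update} updates their types.

In the remaining case, let $s$ be the released node within distance $\rho_q$ of $Q$. Call a type of level $i$ \emph{anchored} if each of its components has an entry within distance $\rho_p$ of $s$. By (\ref{eq:dist}), a tuple that starts in $Q$ and is connected at level $i+1$ is connected or anchored at level $i$. Claim \ref{claim:update} gives its new type from the inputs. So it suffices to count the tuples starting in $Q$ that have a given anchored type $\tau$.

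We do so by induction on the number of components. Each component starts in an input part, so the inputs give the number of its realizations, where the first component is required to start in $Q$. The product of these numbers counts the tuples whose restrictions to the components of $\tau$ have the prescribed types. By Claim \ref{claim:compose}, such a tuple has type $\tau$ unless it has fewer components. In that case its type is again anchored, and its count is known by induction and can be subtracted.

Thus each new number is an integer polynomial of bounded size in the numbers of the inputs, chosen according to their values. The labels store these polynomials and the default numbers. This takes $O(\log n)$ bits per level, or $O(1)$ bits in the modular case.

Now let the class be locally mw-decomposable. By Theorem \ref{thm:gaifman}, and since Theorem \ref{thm:main} (2) evaluates sentences, we may assume that $\varphi$ is $t$-local. Define components using distance at most $2t+1$ in $G$. On the tuples with prescribed components, $\varphi$ is equivalent to a Boolean combination of $t$-local formulas, each concerning one component \cite{Fri}. Write this combination as a disjoint disjunction of conjunctions. The same subtraction then expresses the answer as a fixed polynomial in numbers of connected tuples satisfying local formulas.

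Take a cover for radius $m(2t+1)$, and split each such number according to the home $U$ of the first entry. Each term is a counting query on $G[U]$ with one more color. We store the default total and correct it as in the proof of Theorem \ref{thm:main} (2).
\end{proof}

The bound $\log^2 n$ is optimal already for bounded clique-width. The ancestor relation of a rooted tree has bounded clique-width, and the distance between two nodes is the number of nodes that are ancestors of exactly one of them. Distance labels for trees require $\Omega(\log^2n)$ bits \cite{GPPR}.

\section{Conclusion}

On hereditary classes, FO queries with set arguments have subpolynomial labels exactly when the class is monadically dependent. They have logarithmic labels whenever the class is locally mw-decomposable. For the logarithmic schemes, encoding in polynomial time requires the decompositions, and it is open whether merge sequences of bounded width can be found efficiently. We also have no converse at the logarithmic scale.

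\begin{question}
Which hereditary classes have a $\log$-labeling scheme for every FO query with set arguments?
\end{question}

\end{document}
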